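\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sd}{sd}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textit{Proof}: }

\title{Noncommutative Stresses and Van Kampen's Obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
A planar graph without triangles has at most twice as many edges as vertices. This paper proves the corresponding statement in every dimension, together with an $\ell^2$-homological strengthening of it.

Chapter 5 of Nevo's thesis \cite{Nevo}, following Kalai and Sarkaria, proposes a way to bound the face numbers of an embedded complex. Too many faces produce a generic stress, and a generic stress should force Van Kampen's obstruction to be nonzero. We carry out this plan for stresses whose coefficients do not commute: the coefficients attached to two vertices commute only when the vertices are adjacent. The results are as follows.
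\begin{itemize}
\item If a $k$-dimensional flag complex embeds in $S^{2k}$, then the top $\ell^2$-Betti number of its right-angled Coxeter group is zero. This was conjectured by Davis and Okun, who proved it for $k=1$.
\item If a $k$-dimensional flag or balanced complex embeds in $S^{2k}$, then $f_k\leq 2f_{k-1}$, and the constant $2$ is optimal. The balanced case was conjectured by Kalai, Nevo and Novik.
\item Singer's conjecture holds for the right-angled Coxeter group of the barycentric subdivision of any regular CW-sphere. Avramidi, Okun and Schreve proved this for triangulated spheres of odd dimension and for boundaries of simplices.
\end{itemize}
The embeddings are only assumed to be topological. Singer's conjecture for arbitrary flag spheres is not settled here; see Section \ref{sec:open}.

\section{Basic Definitions and Concepts}
\subsection{Basics of simplicial complexes}
Let $K$ be a finite simplicial complex on a vertex set $V$. We write $K_i$ for its set of $i$-dimensional faces, so that $K_{-1}=\{\emptyset\}$, and $f_i=|K_i|$. The link of a vertex $v$ is $\lk(v,K)$, and $K\setminus v$ consists of the faces that avoid $v$.

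The complex $K$ is \emph{flag} if every clique of its graph is a face. A $k$-dimensional complex is \emph{balanced} if its graph is $(k+1)$-colorable. We call it \emph{thin} if none of its $k$-faces lies in a clique with $k+2$ vertices. Flag complexes and balanced complexes are thin, and the thin graphs are the triangle-free ones.

A \emph{$k$-cycle} with coefficients in an $\F$-vector space is a family $(x_\sigma)_{\sigma\in K_k}$ such that $\sum_{\sigma\supset\rho}x_\sigma=0$ for all $\rho\in K_{k-1}$. For $k=-1$ there is no condition.

\subsection{Van Kampen's obstruction}
Order $V$ linearly. For $k$-faces $\sigma=\{a_0<\dots<a_k\}$ and $\tau=\{t_0<\dots<t_k\}$, write $\sigma\prec\tau$ if
$$a_0<t_0<a_1<t_1<\dots<a_k<t_k .$$
By convention $\emptyset\prec\emptyset$. We say that $\sigma$ and $\tau$ \emph{alternate} if $\sigma\prec\tau$ or $\tau\prec\sigma$. This property is unchanged by a cyclic rotation of the order.

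Let $\dim K=k\geq1$. The unordered deleted product of $K$ has a cell $\{\sigma,\tau\}$ for each pair of disjoint nonempty faces. The indicator function of the alternating pairs of $k$-faces is a $2k$-cocycle on it. Its class $o(K)$, with $\F$ coefficients, is \emph{Van Kampen's obstruction}. See \cite[Section 5.2]{Nevo} for more details.

\begin{thm}[Van Kampen \cite{VK}, Wu \cite{Wu}]\label{thm:VK}
If a complex $K$ of dimension $k\geq 1$ embeds in $S^{2k}$, then $o(K)=0$.
\end{thm}

We shall also compare faces that intersect. Let $k\geq0$. A $k$-face $\tau$ as above cuts $V$ into the arcs
$$I_0=\{u: u\leq t_0 \text{ or } u>t_k\},\qquad I_j=\{u: t_{j-1}<u\leq t_j\}\quad(1\leq j\leq k).$$
Write $\sigma\pitchfork\tau$ if the $k$-face $\sigma$ has exactly one vertex in each of these arcs.

\begin{lem}\label{lem:arcs}
Let $\sigma,\tau$ be $k$-faces, $k\geq 0$.
\begin{enumerate}
\item[(a)] If $\sigma\cap\tau=\emptyset$, then $\sigma\pitchfork\tau$ iff $\sigma$ and $\tau$ alternate.
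\item[(b)] If $\sigma\cap\tau=\{v\}$ with $v=\min V$, then $\sigma\pitchfork\tau$ iff $\sigma\setminus v\prec\tau\setminus v$.
\item[(c)] For fixed $\tau$, every $k$-cycle $x$ satisfies $\sum_{\sigma:\,\sigma\pitchfork\tau}x_\sigma=0$.
\end{enumerate}
\end{lem}
\pf In (a), a vertex of $\sigma$ in $I_0$ lies either before $t_0$ or after $t_k$. These two cases correspond to $\sigma\prec\tau$ and to $\tau\prec\sigma$. In (b), $a_0=t_0\in I_0$, and the remaining conditions read $a_1<t_1<\dots<a_k<t_k$.

For (c), add the cycle conditions over all $(k-1)$-faces $\rho$ with one vertex in each of $I_1,\dots,I_k$. A $k$-face $\sigma$ contains one such $\rho$ if $\sigma\pitchfork\tau$, and zero or two otherwise. $\square$

\subsection{Basics of right-angled Coxeter groups}
For a graph $\Gamma$ on $V$ let
$$W=\langle s_v\ (v\in V) : s_v^2=1,\ \ s_us_v=s_vs_u \text{ for } uv\in\Gamma\rangle .$$
For $S\subseteq V$, the subgroup $W_S=\langle s_v:v\in S\rangle$ is the group of the induced graph $\Gamma[S]$. Killing the other generators retracts $W$ onto $W_S$.

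Let $G$ be the kernel of the abelianization map $W\to(\mathbb Z/2)^V$, and let $G_S=G\cap W_S$. The retraction maps $G$ onto $G_S$. The group $G$ embeds in a right-angled Artin group (see \cite{DJ,HW}), so it is residually torsion-free nilpotent \cite{DK}. In $\F[W]$ put
$$\eps_v=1+s_v,\qquad \eps_\sigma=\prod_{v\in\sigma}\eps_v\quad\text{for a clique }\sigma .$$
Note that $\eps_v^2=0$.

Let $L$ be the flag complex with graph $\Gamma$. Its \emph{Davis complex} $\Sigma$ is the contractible cube complex with a $|\sigma|$-dimensional cube for each coset $W_\sigma w$, $\sigma\in L$. The group $G$ acts on $\Sigma$ freely, with compact quotient. The \emph{$\ell^2$-Betti number} $\beta_i(L)$ is the von Neumann $G$-dimension of the $i$-th reduced $\ell^2$-homology of $\Sigma$, divided by $[W:G]$. Call $L$ \emph{$\ell^2$-acyclic} if all $\beta_i(L)$ vanish. The following facts are standard; see \cite{DO}.
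\begin{enumerate}
\item[(F1)] $\beta_i(L)=0$ for $i>\dim L+1$.
\item[(F2)] $S^0$ is $\ell^2$-acyclic. So is any join with an $\ell^2$-acyclic factor (K\"unneth).
\item[(F3)] If $\lk(v,L)$ is $\ell^2$-acyclic, then $\beta_i(L)=\beta_i(L\setminus v)$ for all $i$ (Mayer--Vietoris).
\item[(F4)] If $L$ triangulates $S^{n-1}$, then $\beta_i(L)=\beta_{n-i}(L)$ (Poincar\'e duality).
\end{enumerate}

\section{Embeddability of Flag and Balanced Complexes}
\subsection{Three conjectures}
Adiprasito \cite{Adi} proved that $f_k\leq(k+2)f_{k-1}$ for every $k$-complex with a piecewise linear embedding in $S^{2k}$. Euler's bound for bipartite planar graphs suggests that a much smaller constant should suffice in the balanced case.

\begin{conj}[Kalai, Nevo and Novik \cite{KNN}]\label{conj:KNN}
If a balanced $k$-complex embeds in $S^{2k}$, then $f_k\leq 2f_{k-1}$.
\end{conj}

The second conjecture is the case of right-angled Coxeter groups in Singer's conjecture on aspherical manifolds.

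\begin{conj}[Singer]\label{conj:Singer}
If $L$ is a flag triangulation of $S^{n-1}$, then $\beta_i(L)=0$ for $i\neq n/2$.
\end{conj}

Davis and Okun \cite{DO} proved it for $n\leq4$. Avramidi, Okun and Schreve \cite{AOS2} proved it for the barycentric subdivision of the boundary of a simplex and, for even $n$, of any triangulated sphere. They also showed that its mod $p$ analogue fails for odd primes $p$ \cite{AOS1}. The third conjecture arose in the study of the second.

\begin{conj}[Davis and Okun \cite{DO}]\label{conj:DO}
If a flag $k$-complex $K$ embeds in $S^{2k}$, then $\beta_{k+1}(K)=0$.
\end{conj}

The case $k=1$ is proved in \cite{DO} by means of Andreev's theorem. In higher dimensions, Avramidi, Davis, Okun and Schreve \cite{ADOS} proved it for octahedralizations. These are the complexes that correspond to right-angled Artin groups.

\subsection{Statement of results}
\begin{thm}\label{thm:L2}
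Let $K$ be a flag complex of dimension $k\geq1$ with $o(K)=0$. Then $\beta_{k+1}(K)=0$.
\end{thm}

\begin{thm}\label{thm:Euler}
Let $K$ be a thin complex of dimension $k\geq1$ with $o(K)=0$. Then $f_k(K)\leq2f_{k-1}(K)$.
\end{thm}

By Theorem \ref{thm:VK}, Conjectures \ref{conj:DO} and \ref{conj:KNN} follow.

\begin{thm}\label{thm:Singer}
Let $T$ be a regular CW-complex homeomorphic to $S^{n-1}$, $n\geq1$. Its barycentric subdivision satisfies $\beta_i(\sd T)=0$ for all $i\neq n/2$.
\end{thm}

\noindent\textbf{Remarks}: (1) The constant in Theorem \ref{thm:Euler} cannot be lowered. Join $S^0$ with $k$ copies of an $N$-point set. The result is flag and balanced, and it embeds in $S^0*S^1*\dots*S^1=S^{2k}$. It has $f_k=2N^k$ and $f_{k-1}=N^k+2kN^{k-1}$.

(2) The proofs draw on the following earlier ideas.
\begin{itemize}
\item The outline, from a generic stress to Van Kampen's obstruction, is that of \cite[Chapter 5]{Nevo}. Moving one vertex in order to pass to a link is modeled on \cite[Proposition 4.6.1]{Nevo}.
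\item A cycle in the deleted product is built from a top homology class in \cite{ADOS}.
\item Papadakis and Petrotou \cite{PP} introduced differentiation in characteristic $2$ as a way to show that a generic quadratic expression is nonzero. Their derivations act on a commutative field. Ours act on a noncommutative ring and take values in a bimodule, as in Fox calculus.
\end{itemize}

\section{Generic Coefficients}
\subsection{The ring $\Lambda$}
We quote two results about division rings. The rank of a matrix $A$ over a division ring $U$ is denoted by $\rk_UA$.

\begin{thm}[Jaikin-Zapirain \cite{JZ}]\label{thm:JZ}
Let $G$ be a finitely generated, residually torsion-free nilpotent group, and let $E$ be a field. There is a division ring $\D_E$ that contains $E[G]$, is generated by it as a division ring, and has the following properties for every matrix $A$ over $E[G]$.
\begin{enumerate}
\item[(a)] $\rk_U\varphi(A)\leq\rk_{\D_E}A$ for every homomorphism $\varphi$ from $E[G]$ to a division ring $U$.
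\item[(b)] For some torsion-free nilpotent quotient $N$ of $G$, equality holds in (a) for the natural map to the Ore division ring of fractions of $E[N]$.
\item[(c)] For $E=\mathbb Q$, $\rk_{\D_E}A$ is the von Neumann rank of $A$.
\end{enumerate}
\end{thm}

\begin{thm}[Cohn {\cite[Sections 2.6, 2.9 and Chapter 7]{Cohn}}]\label{thm:Cohn}
\mbox{}
\begin{enumerate}
\item[(a)] Let $U$ be a division ring generated by the image of a ring $R$. Then $U$ is determined, up to an isomorphism compatible with $R$, by the ranks over $U$ of the matrices over $R$. Each element of $U$ is an entry of the inverse of a square matrix over $R$ that is invertible over $U$.
\item[(b)] If $X$ is a bimodule over a division ring $D$, then the completed tensor ring $\prod_{n\geq0}X^{\otimes_D n}$ is a semifir. In particular it embeds in a division ring.
\end{enumerate}
\end{thm}

Return to the groups $G\subseteq W$ of a graph $\Gamma$, and put $\D=\D_{\F}$. For $J\subseteq V$ let $s_J$ be the product of the generators $s_v$, $v\in J$, in increasing order. These elements represent the cosets of $G$. An \emph{involution} of a ring will mean an anti-automorphism whose square is the identity.

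\begin{lem}\label{lem:ring}
There is a ring $\Lambda=\Lambda(\Gamma)$, containing $\F[W]$ and $\D$, with the following properties.
\begin{enumerate}
\item[(a)] $\Lambda=\bigoplus_{J\subseteq V}s_J\D$. This is a grading by $(\mathbb Z/2)^V$, with $\D$ in degree zero.
\item[(b)] The map $w\mapsto w^{-1}$ on $W$ extends to an involution $*$ of $\Lambda$ that preserves $\D$.
\item[(c)] For $S\subseteq V$, let $\D_S$ be the division subring generated by $\F[G_S]$, and let $\Lambda_S=\bigoplus_{J\subseteq S}s_J\D_S$. Then $\Lambda_S$ is a graded subring which, with its involution, is a copy of $\Lambda(\Gamma[S])$. Moreover, $\Lambda$ is a free left $\Lambda_S$-module.
\end{enumerate}
\end{lem}
\pf Conjugation by $w\in W$ is an automorphism of $\F[G]$. Applying Theorem \ref{thm:JZ}(a) to it and to its inverse, we see that it preserves ranks. By Theorem \ref{thm:Cohn}(a) it extends to $\D$. The same argument, with the opposite ring of $\D$ as target, extends $g\mapsto g^{-1}$ to an anti-automorphism of $\D$.

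These extensions are unique, since $\F[G]$ generates $\D$. Hence they satisfy the same relations as on $\F[G]$. So $\Lambda=\F[W]\otimes_{\F[G]}\D$ is a ring, a crossed product of $\D$ with $W/G$, and $(wa)^*=a^*w^{-1}$ defines an involution on it. This gives (a) and (b).

Every homomorphism from $\F[G_S]$ to a division ring extends to $\F[G]$, by the retraction. Therefore $\D_S$ satisfies Theorem \ref{thm:JZ}(a) for the group $G_S$. By Theorem \ref{thm:Cohn}(a) it is the division ring attached to $G_S$, and this identifies $\Lambda_S$ with $\Lambda(\Gamma[S])$.

Finally, let $b$ run over a basis of $\D$ as a left $\D_S$-space, and let $J$ run over the subsets of $V\setminus S$. By (a), the elements $b\,s_J$ form a left $\Lambda_S$-basis of $\Lambda$. $\square$

\subsection{Moving one vertex}
Fix $v\in V$ and let $S$ be its set of neighbors in $\Gamma$. Consider the $\Lambda$-bimodule
$$M=\Lambda\otimes_{\Lambda_S}\Lambda,\qquad z=1\otimes1\in M.$$
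The element $z$ commutes with $\Lambda_S$. The formula $(azb)^*=b^*za^*$ defines an additive map on $M$, whose square is the identity. It satisfies $(amb)^*=b^*m^*a^*$ for $m\in M$.

\begin{prop}\label{prop:der}
There is a derivation $\delta:\Lambda\to M$ such that
$$\delta(\eps_v)=z\eps_v+\eps_vz,\qquad \delta(\eps_u)=0\ \ (u\neq v),\qquad \delta(a^*)=\delta(a)^*\ \ (a\in\Lambda).$$
\end{prop}
\pf Let $P=\prod_{n\geq0}M^{\otimes_\Lambda n}$ be the completed tensor ring. We call its $n$-th factor the part of \emph{order} $n$. The element $1+z$ is a unit of $P$, and it commutes with $s_u$ for $u\in S$. Hence
$$\varphi(s_v)=(1+z)s_v(1+z)^{-1},\qquad\varphi(s_u)=s_u\ \ (u\neq v)$$
respects the relations of $W$ and defines a homomorphism $\varphi:\F[W]\to P$. The order zero part of $\varphi(a)$ is $a$. We shall extend $\varphi$ to $\Lambda$.

The grading of $\Lambda$ by $(\mathbb Z/2)^V$ induces gradings of $M$ and $P$, in which $z$ has degree zero. Let $M_0$ and $P_0$ be the degree zero parts. Every homogeneous component of $\Lambda$ contains a unit, so $M\cong M_0\otimes_\D\Lambda$. By induction, $M^{\otimes_\Lambda n}\cong M_0^{\otimes_\D n}\otimes_\D\Lambda$. Thus $P_0$ is the completed tensor ring of the $\D$-bimodule $M_0$. By Theorem \ref{thm:Cohn}(b) it lies in a division ring $U$. As $\varphi$ preserves degrees, $\varphi(\F[G])\subseteq P_0$.

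Suppose that a square matrix $B$ over $\F[G]$ is invertible over $\D$. Then $\varphi(B)$ is invertible over $P_0$, because its order zero part is invertible. Applying this to square submatrices gives $\rk_U\varphi(A)\geq\rk_\D A$ for every matrix $A$ over $\F[G]$. The reverse inequality is Theorem \ref{thm:JZ}(a). By Theorem \ref{thm:Cohn}(a), $\varphi$ extends to a homomorphism $\D\to U$. Each $a\in\D$ is an entry of some $B^{-1}$, so $\varphi(a)$ is the corresponding entry of $\varphi(B)^{-1}$. Hence $\varphi(a)$ lies in $P_0$ and has order zero part $a$.

For $w\in W$, the homomorphisms $a\mapsto\varphi(waw^{-1})$ and $a\mapsto\varphi(w)\varphi(a)\varphi(w)^{-1}$ agree on $\F[G]$, hence on $\D$. So $\varphi(wa)=\varphi(w)\varphi(a)$ extends $\varphi$ to a homomorphism $\Lambda\to P$, whose order zero part is the identity. Its order one part $\delta$ is therefore a derivation, and it takes the stated values on the $\eps_u$.

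The map $a\mapsto\delta(a^*)^*$ is also a derivation, and it agrees with $\delta$ on $\F[W]$. The set where two derivations agree is a subring that contains the inverse of each of its elements invertible in $\Lambda$. In our case it thus contains $\D$, and so it is all of $\Lambda$. $\square$

\section{Stresses and Van Kampen's Obstruction}
In this section $K$ is a complex whose graph is contained in $\Gamma$, and $\Lambda=\Lambda(\Gamma)$.

\subsection{The cycle of a stress}
\begin{de}
A \emph{$k$-stress} of $K$ is a $k$-cycle $\omega$ with coefficients in $\Lambda$ such that $\omega_\sigma\in\eps_u\Lambda$ whenever $u\in\sigma$. For a $k$-stress put
$$Q(\omega)=\sum_{\sigma\prec\tau}\omega_\sigma^*\,\omega_\tau\in\Lambda .$$
\end{de}

A \emph{trace}, in $\Lambda$ or in $M$, is an element of the form $a+a^*$. We write $\equiv$ for congruence modulo the additive group of traces. Thus $a\equiv a^*$, and in particular $\omega_\sigma^*\omega_\tau\equiv\omega_\tau^*\omega_\sigma$. So for $k\geq0$ the class of $Q(\omega)$ is a sum over unordered alternating pairs. It does not change when the order of $V$ is rotated.

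\begin{lem}\label{lem:trace}
Let $\dim K=k\geq1$ and $o(K)=0$. Then $Q(\omega)$ is a trace for every $k$-stress $\omega$.
\end{lem}
\pf Give the cell $\{\sigma,\tau\}$, where $\sigma,\tau$ are disjoint $k$-faces, the class of $\omega_\sigma^*\omega_\tau$ modulo traces. This defines a $2k$-chain of the unordered deleted product.

If $\sigma$ and $\tau$ share a vertex $u$, then $\omega_\sigma^*\omega_\tau\in\Lambda\eps_u^2\Lambda=0$. Hence, for disjoint $\rho\in K_{k-1}$ and $\tau\in K_k$, the coefficient of $\{\rho,\tau\}$ in the boundary of our chain is the class of
$$\sum_{\sigma\supset\rho,\ \sigma\cap\tau=\emptyset}\omega_\sigma^*\omega_\tau=\Big(\sum_{\sigma\supset\rho}\omega_\sigma\Big)^*\omega_\tau=0 .$$
So the chain is a cycle. The cocycle representing $o(K)$ evaluates on it to the class of $Q(\omega)$. This cocycle is a coboundary, so the value is zero. $\square$

\subsection{Reduction to a link}
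The next statement is the main step. It makes no assumption about embeddability.

\begin{thm}\label{thm:key}
Let $\omega$ be a $k$-stress, $k\geq-1$. Suppose that $\omega_{\sigma_0}\neq0$ for a $k$-face $\sigma_0$ that is a maximal clique of $\Gamma$. Then $Q(\omega)$ is not a trace.
\end{thm}
\pf We use induction on $k$. If $k=-1$, then the empty clique is maximal, so $V=\emptyset$ and $\Lambda=\F$. Here $Q(\omega)=1$, and the only trace is $0$.

Let $k\geq0$. Choose $v\in\sigma_0$ and rotate the order so that $v=\min V$. Take $S$, $M$, $z$ and $\delta$ as in Proposition \ref{prop:der}. We first show that
\begin{equation}\label{eq:link}
\delta Q(\omega)\ \equiv\sum_{\sigma'\prec\tau'}\omega_{v\cup\sigma'}^*\;z\;\omega_{v\cup\tau'},
\end{equation}
where $\sigma',\tau'$ run over the $(k-1)$-faces of $\lk(v,K)$.

Put $x_\sigma=\delta(\omega_\sigma)^*=\delta(\omega_\sigma^*)$. By additivity, $x$ is a $k$-cycle with coefficients in $M$. The Leibniz rule gives
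$$\delta Q(\omega)=\sum_{\sigma\prec\tau}\big(x_\sigma\omega_\tau+\omega_\sigma^*x_\tau^*\big)\equiv\sum_{\sigma\prec\tau}\big(x_\sigma\omega_\tau+x_\tau\omega_\sigma\big).$$
By Lemma \ref{lem:arcs}(a), the right side is the sum of $x_\sigma\omega_\tau$ over the disjoint ordered pairs with $\sigma\pitchfork\tau$. By Lemma \ref{lem:arcs}(c), the sum over all ordered pairs with $\sigma\pitchfork\tau$ is zero. Therefore
\begin{equation}\label{eq:meet}
\delta Q(\omega)\ \equiv\sum_{\sigma\pitchfork\tau,\ \sigma\cap\tau\neq\emptyset}x_\sigma\omega_\tau .
\end{equation}
There are two kinds of terms in this sum.

\emph{Case 1}: $\sigma\cap\tau$ contains a vertex $u\neq v$. Write $\omega_\sigma=\eps_ua$. Then $\delta(\omega_\sigma)=\eps_u\delta(a)$, so $x_\sigma\in M\eps_u$. As $\omega_\tau\in\eps_u\Lambda$, we get $x_\sigma\omega_\tau=0$.

\emph{Case 2}: $\sigma\cap\tau=\{v\}$. Write $\omega_\sigma=\eps_va$. Then
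$$\delta(\omega_\sigma)=z\omega_\sigma+\eps_v\big(za+\delta(a)\big),$$
so $x_\sigma\in\omega_\sigma^*z+M\eps_v$. As $\omega_\tau\in\eps_v\Lambda$, we get $x_\sigma\omega_\tau=\omega_\sigma^*z\omega_\tau$.

Now Lemma \ref{lem:arcs}(b) turns (\ref{eq:meet}) into (\ref{eq:link}).

Next we descend to the ring $\Lambda_S$. Choose a left $\Lambda_S$-basis of $\Lambda$, by Lemma \ref{lem:ring}(c). Let $\pi:\Lambda\to\Lambda_S$ be one of its coordinate functions, chosen so that $\pi(\omega_{\sigma_0})\neq0$. Define
$$\alpha_{\sigma'}=\pi(\omega_{v\cup\sigma'})\qquad\text{for the $(k-1)$-faces $\sigma'$ of }\lk(v,K).$$
The cycle conditions for $\omega$ at the faces containing $v$ show that $\alpha$ is a $(k-1)$-cycle of $\lk(v,K)$. If $u\in\sigma'$, then $\eps_u\in\Lambda_S$, and the left $\Lambda_S$-linearity of $\pi$ gives $\alpha_{\sigma'}\in\eps_u\Lambda_S$. So $\alpha$ is a $(k-1)$-stress with respect to the graph $\Gamma[S]$. It is nonzero on $\sigma_0\setminus v$, which is a maximal clique of $\Gamma[S]$. By the induction hypothesis, $Q(\alpha)$ is not a trace in $\Lambda_S$.

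Define an additive map
$$\Pi:M\to\Lambda_S,\qquad \Pi(a^*zb)=\pi(a)^*\pi(b).$$
It is well defined, because for $\lambda\in\Lambda_S$ both $(a^*\lambda)zb$ and $a^*z(\lambda b)$ are sent to $\pi(a)^*\lambda\pi(b)$. It commutes with $*$, and so does $\delta$. Hence both maps take traces to traces. Applying $\Pi$ to (\ref{eq:link}) gives
$$\Pi\,\delta\,Q(\omega)\equiv Q(\alpha).$$
If $Q(\omega)$ were a trace, then $Q(\alpha)$ would be one too. $\square$

\begin{cor}\label{cor:free}
Let $K$ be thin, of dimension $k\geq1$, and let $\Gamma$ be its graph. If $o(K)=0$, then $K$ has no nonzero $k$-stress.
\end{cor}
\pf Every $k$-face is a maximal clique of $\Gamma$. Combine Lemma \ref{lem:trace} with Theorem \ref{thm:key}. $\square$

\medskip\noindent\textbf{Remark}: Maximality of the clique is needed. The boundary of a $(k+1)$-simplex embeds in $S^{2k}$, yet the constant function $\eps_V$ is a nonzero $k$-stress on it.

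\section{Face Numbers and $\ell^2$-Homology}
\subsection{Proof of Theorem \ref{thm:Euler}}
Let $\Gamma$ be the graph of $K$. Consider the right $\D$-spaces
$$C_j=\bigoplus_{\sigma\in K,\ |\sigma|=j}\eps_\sigma\Lambda ,$$
and let $\partial:C_{k+1}\to C_k$ be the sum of the inclusions $\eps_\sigma\Lambda\subseteq\eps_{\sigma\setminus v}\Lambda$, $v\in\sigma$. An element of $\ker\partial$ is a $k$-stress. By Corollary \ref{cor:free}, $\partial$ is injective.

The elements $\eps_\sigma s_J$ with $J\subseteq V\setminus\sigma$ form a $\D$-basis of $\eps_\sigma\Lambda$. They span, because the elements $s_Is_J$ with $I\subseteq\sigma$ represent the cosets of $G$, and $\eps_\sigma s_I=\eps_\sigma$. They are independent, because they involve disjoint sets of degrees. Thus $\dim_\D C_j=2^{|V|-j}f_{j-1}$. Injectivity now gives
$$2^{|V|-k-1}f_k\leq2^{|V|-k}f_{k-1},$$
as required. $\square$

\subsection{Proof of Theorem \ref{thm:L2}}
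Let $\Sigma$ be the Davis complex of $K$; it has dimension $k+1$. Let $A$ be the matrix over $\mathbb Z[G]$ of its top boundary map, acting on columns of length $m$. We must show that $A$ has von Neumann rank $m$.

Represent the cube $W_\sigma w$ by the sum of its vertices, which is $\eps_\sigma w\in\F[W]$. Its two facets in direction $v$ are $W_{\sigma\setminus v}w$ and $W_{\sigma\setminus v}s_vw$, and their representatives add up to $\eps_\sigma w$. So the mod $2$ chain complex of $\Sigma$ consists of the modules $\bigoplus_\sigma\eps_\sigma\F[W]$, with boundary maps given by inclusions. Tensoring its top map with $\D$ over $\F[G]$ gives the map $\partial$ of the previous proof. As flag complexes are thin, $\partial$ is injective. Hence $A$ has rank $m$ over $\D$.

By Theorem \ref{thm:JZ}(b), $A$ acts injectively on $\F[N]^m$ for some torsion-free nilpotent quotient $N$ of $G$. Then it acts injectively on $\mathbb Z[N]^m$: a nonzero vector in the kernel could be divided by $2$ until it became nonzero mod $2$. Clearing denominators, we see that $A$ has rank $m$ over the Ore division ring of $\mathbb Q[N]$. By Theorem \ref{thm:JZ}(a) and (c) for $E=\mathbb Q$, its von Neumann rank is $m$. $\square$

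\subsection{Proof of Theorem \ref{thm:Singer}}
The vertices of $\sd T$ are the cells of $T$, and its faces are the chains of cells. In particular it is flag. We use induction on $n$. The case $n=1$ is (F2), so let $n\geq2$. The method of discarding vertices with $\ell^2$-acyclic links is taken from \cite{DO,AOS2}.

Delete from $\sd T$ the vertices that are cells of odd dimension, one at a time, in order of decreasing dimension. When a $j$-cell $F$ is deleted, all the cells in its boundary are still present. So its link at that moment is a join with $\sd(\partial F)$ as a factor. Here $\partial F$ is a regular CW-sphere of dimension $j-1$, with $j$ odd and $j<n$. By the induction hypothesis $\sd(\partial F)$ is $\ell^2$-acyclic. By (F2) and (F3), the deletion changes no $\ell^2$-Betti number.

What remains is the flag complex $K$ of chains of even-dimensional cells, and $\beta_i(\sd T)=\beta_i(K)$ for all $i$.

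If $n=2k$, then $\dim K=k-1$, and (F1) gives $\beta_i(K)=0$ for $i>k$.

If $n=2k+1$, then $\dim K=k$ and $K$ is a subcomplex of the $2k$-sphere $\sd T$. Theorems \ref{thm:VK} and \ref{thm:L2} give $\beta_{k+1}(K)=0$, and (F1) covers the larger indices.

In both cases $\beta_i(\sd T)=0$ for $i>n/2$. By (F4), the same holds for $i<n/2$. $\square$

\section{Open problems}\label{sec:open}
\begin{enumerate}
\item Prove Conjecture \ref{conj:Singer} for all flag spheres. Theorem \ref{thm:key} detects a $k$-stress only on maximal cliques. In a flag $2k$-sphere no $k$-face is maximal, so a further invariant is needed.
\item For a flag complex $K$ of dimension larger than $k$ that embeds in $S^{2k}$, is $\beta_{k+1}(K)=0$?
\item Find the lower order terms in Theorem \ref{thm:Euler}, and describe the extremal complexes. For $k=1$ the sharp form is $f_1\leq2f_0-4$ when $f_0\geq3$.
\item Can Theorem \ref{thm:Euler} be proved for flag complexes by algebraic shifting over a commutative field?
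\end{enumerate}

\end{document}
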